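# The optimal loss of derivatives under condition (Ψ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pseudodifferential operator of principal type satisfying condition (Ψ) is locally solvable with a loss of $1+\epsilon$ derivatives, for every $\epsilon>0$. The best previous loss was $3/2$, and a loss of $1$ is known to be false. The neighborhood does not depend on the Sobolev index, and smooth data have smooth local solutions. The results also hold for systems of principal type with constant characteristics.

## 1. Introduction

Let $P$ be a properly supported classical pseudodifferential operator of order $m$ on a smooth manifold, with principal symbol $p$. We assume that $P$ is of principal type:
$$p(x,\xi)=0,\ \xi\ne0\quad\Longrightarrow\quad \partial_\xi p(x,\xi)\neq0. \tag{1.1}$$
Condition (Ψ) says that, for elliptic $a$, $\operatorname{Im}(ap)$ does not change sign from $-$ to $+$ along the oriented bicharacteristics of $\operatorname{Re}(ap)$. Solvability with loss $\sigma$ means that $Pu=g\in H^s$ has a local solution in $H^{s+m-\sigma}$.

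Nirenberg and Treves [NT] conjectured that (Ψ) characterizes local solvability. The following results are known.

- Condition (Ψ) is necessary (Moyer and Hörmander; see [H2, §26.4]).
- The loss is $1$ under the stronger condition (P) (Beals and Fefferman [BF]), and under (Ψ) in dimension two (Lerner [L1]). Under (P), Hörmander [H1] obtained smooth and semiglobal solutions.
- In dimension three, (Ψ) does not imply solvability with loss $1$ (Lerner [L2]).
- Dencker proved the conjecture with loss $2$ [D1], and then with loss $3/2+\epsilon$ [D2]. Lerner [L3] obtained $3/2$, in a neighborhood depending on $s$.
- Dencker [D3] obtained the loss $3/2$ for systems of principal type with constant characteristics. Dencker and Wittsten [DW] studied the range of these systems when (Ψ) fails.

Lerner [L3, §1.2] wrote that "one should probably expect a loss of $1+\epsilon$ derivatives", and that his methods are "strictly limited to providing a 3/2 loss". We prove the expected result.

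**Theorem 1.** *Suppose that $p$ satisfies (1.1) and (Ψ). For every point $x_0$ and every $\epsilon>0$ there is a neighborhood $V$ of $x_0$ with the following properties.*

*(a) For every $s\in\mathbb R$ and $g\in H^s_{\rm loc}$ there is $u\in H^{s+m-1-\epsilon}_{\rm loc}$ with $Pu=g$ in $V$.*

*(b) For every $g\in C^\infty$ there is $u\in C^\infty$ with $Pu=g$ in $V$.*

*The same holds for square systems of principal type with constant characteristics, in the sense of [D3, DW], with $p$ the eigenvalue of the principal symbol that is close to zero.*

By [L2], part (a) is false for $\epsilon=0$, so it is optimal in the Sobolev scale. To my knowledge, (b) was also open under (Ψ). Our neighborhood depends on $\epsilon$, and we make no semiglobal claim.

**Method.** We show that $\partial_t-f^w$ has no quasimode whose error is a positive power of the semiclassical parameter. Through each point where $f$ can change sign, we follow a trajectory of a time average of $f$, and stop when the time integral of $|f|$ along it reaches a threshold.

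If this happens early, $f$ is essentially a polynomial there. A wave packet transform gives a Cauchy–Riemann equation in the plane, condition (Ψ) becomes subharmonicity, and the quasimode is small (§§4–6). At the remaining points, the sign change surfaces are pinched between two nearly equal smooth hypersurfaces. There we smooth the quasimode along the trajectories (§7), after which a monotone multiplier loses almost nothing (§8).

The signed distance and its Wick quantization as a multiplier come from [D1, L3]. Subharmonicity on two-dimensional bicharacteristics was used under (P) in [H1], and our choice of scale is inspired by [H2, Ch. 27]. Lemma 5 is a Noetherian argument of the kind introduced by Bautin. We use the Weyl calculus and Egorov's theorem as in [Z].

## 2. Reduction to a weighted estimate

Write $X=(x,\xi)\in\mathbb R^{2n}$ and $H_ab=\{a,b\}$. Gradients and Hessians are taken in $X$. Let $f_0\in C_c^\infty(\mathbb R^{1+2n})$ be real and satisfy
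$$f_0(t,X)>0,\ t'>t\quad\Longrightarrow\quad f_0(t',X)\ge0. \tag{2.1}$$
Let $\omega_0\in C_c^\infty$ be matrix valued, and put $P_h=\partial_t-h^{-1}\mathrm{Op}_h(f_0)-\mathrm{Op}_h(\omega_0)$, with the semiclassical Weyl quantization.

**Theorem 2.** *Let $\chi_0,\chi_1\in C_c^\infty(\mathbb R^{2n})$, with $\chi_1=1$ near $\operatorname{supp}\chi_0$. For every $\epsilon>0$ there is $T>0$ such that, for small $h$ and $u\in C_c^\infty((-T,T);L^2)$,*
$$\|\mathrm{Op}_h(\chi_0)u\|\le h^{-\epsilon}\|\mathrm{Op}_h(\chi_1)P_hu\|+h^{1/4}\|u\|.$$

*Theorem 2 implies Theorem 1.* Work in a chart with $x_0=0$, and put $Q=P^*$. Let $\varphi$ be a cutoff in $\xi\neq0$, equal to $1$ for $1/4\le|\xi|\le4$. We claim that for each $w=(0,\xi)$ with $1/2\le|\xi|\le2$ there are a cutoff $\chi=1$ near $w$ and a neighborhood $V$ of $0$ such that
$$\|\mathrm{Op}_h(\chi)u\|\le Ch^{m-1-\epsilon}\|\varphi(hD)Qu\|+Ch^{1/4}\|\varphi(hD)u\|+C_kh^k\|u\|_{(-k)} \tag{2.2}$$
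for all $k$ and all $u\in\mathcal E'(V)$.

This is clear at elliptic points. At a characteristic point of a system, [D3, Lemma 4.1] gives elliptic left and right factors that microlocally turn $Q$ into the direct sum of an elliptic system and a system with principal symbol $\bar p\,\mathrm{Id}$. The factors are pseudolocal, so it suffices to treat this last system.

By (1.1), we can choose linear coordinates $(t,x)$ with $\partial_\tau p(w)\ne0$. By Malgrange's preparation and division theorems, an elliptic left factor turns $h^mQ$, near $w$, into
$$hD_t+\mathrm{Op}_h(c_0)+h\,\mathrm{Op}_h(c_1)+O(h^2),$$
where $c_j=c_j(t,X)$ and $c_0$ is scalar. Conjugate by the unitary propagator of $hD_t+\mathrm{Op}_h(\operatorname{Re}c_0)$. This preserves supports in $t$ and gives $-ihP_h+O(h^2)$. By the invariance of (Ψ), $f_0$ satisfies (2.1) after multiplication by a nonnegative cutoff.

Apply Theorem 2, with $\chi_1$ of small support, to the transform of $\theta(t)\zeta(hD_t)\varphi(hD)u$. Here $\zeta$ cuts off near the $\tau$-coordinate of $w$, and $\theta\in C_c^\infty(-T,T)$ equals $1$ near $\overline V$. The commutator with $\theta$ contributes $O(h^\infty)$. The commutator with $\zeta$ contributes only where $Q$ is elliptic. This proves (2.2).

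Take a finite cover and sum over dyadic $h$. For a small ball $V$ independent of $s$, we obtain
$$\|u\|_{(s)}\le C_s\big(\|Qu\|_{(s-m+1+\epsilon)}+\|u\|_{(s-1/4)}\big),\qquad u\in\mathcal E'(\overline V),$$
and the left side is finite whenever the right side is. So the kernel of $Q$ in $\mathcal E'(\overline V)$ is smooth and finite dimensional. It vanishes after $V$ is shrunk. By iteration and compactness, the last term can then be dropped for every $s$.

The Hahn–Banach theorem gives (a). The estimates also show that $Q\mathcal E'(\overline V)$ meets every weakly closed equicontinuous subset of $\mathcal E'$ in a weakly compact set. The closed range theorem for Fréchet spaces then shows that $P:C^\infty\to C^\infty(\overline V)$ is onto, as in [H2, Theorem 26.1.7]. This gives (b). ∎

Put $L=h^{-1/2}$. A dilation turns $\mathrm{Op}_h(c)$ into $c(X/L)^w$. Let $f=L^2f_0(t,X/L)$. Rescaling time, we may assume
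$$|f''|\le1,\qquad |\partial_X^\beta f|\le C_\beta L^{2-|\beta|}.$$
Choose a smooth $\psi_0$ with values in $[-1,0]$, equal to $0$ on $\operatorname{supp}\chi_0$ and to $-1$ near $\operatorname{supp}(1-\chi_1)$. For a constant $K$ with $KT\le1$, set
$$\kappa(t)=\frac{Kt\log L}{L},\qquad \tilde\mu=\Big(|\nabla f|^2+\frac{L^2}{\log^2L}\Big)^{1/2}-\frac L{\log L},$$
$$\psi=\psi_0(X/L)\log L+\int_0^t\kappa\tilde\mu\,dt'.$$
Let $\Gamma_0$ solve $\partial_t\Gamma_0=-\Gamma_0\,\omega_0(t,X/L)$ with $\Gamma_0(0)=\mathrm{Id}$. Define
$$\omega_1=i(H_f\Gamma_0)\Gamma_0^{-1},\qquad \omega=\psi_t+\omega_1+iH_f\psi,\qquad \mathcal P=\partial_t-f^w-\omega^w.$$

For $|t|\le T$, the $X$-derivatives of order $k$ of $\psi$ and $\omega$ are $O((\log L)^{k+1}L^{-k})$. Since $\tilde\mu$ is a convex $1$-Lipschitz function of $\nabla f$, we have $\tilde\mu''\ge-C/L$. Also $0\le|\nabla f|-\tilde\mu\le\min(|\nabla f|,L/\log L)$. Since $t\kappa\ge0$, it follows that
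$$|\nabla\psi|\le C\frac{\log L}L,\qquad \psi''\ge-C\frac{\log L}{L^2}, \tag{2.3}$$
$$|\psi_t+\omega_1|+\big|\psi_t+\omega_1-\kappa|\nabla f|\big|^2\le C|\nabla f|\frac{\log L}{L}, \tag{2.4}$$
with $C$ independent of $K$ and $T$.

**Proposition 3.** *Let $0<\epsilon<1/4$. If $K$ is large, then $T$ is small, and then $L$ is large, we have $\|u\|\le L^\epsilon\|\mathcal Pu\|$ for all $u\in C_c^\infty((-T,T);L^2)$.*

*Proposition 3 implies Theorem 2.* Let $\Xi=e^\psi\Gamma_0$, and write $\chi_j$ for $\chi_j(X/L)$. We have $0\le\psi-\psi_0\log L\le CT\log L$. For small $T$, the calculus gives
$$\mathcal P\Xi^w=\Xi^wP_h+O(L^{-1}),\qquad \Xi^w=O(L^{CT}),\qquad \Xi^w[P_h,\chi_1^w]=O(L^{CT-1}),$$
and $\|\chi_0^wu\|\le C\|\Xi^w\chi_1^wu\|+CL^{-1}\|u\|$. Apply Proposition 3 to $\Xi^w\chi_1^wu$. ∎

## 3. Conventions and tools

To prove Proposition 3, we assume
$$\|u\|=1,\qquad g=\mathcal Pu,\qquad \|g\|\le L^{-\epsilon},$$
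and derive a contradiction. Parameters are chosen in the following order.

1. $R=L^{\epsilon_1}$, with $\epsilon_1/\epsilon$ small depending only on $n$, and an integer $d$ with $R^{d-2}\ge L^{20}$.
2. $\lambda=\epsilon_2\log L$, with $\epsilon_2$ small.
3. A small constant $\alpha_0>0$.
4. $r=L^{\epsilon_3}$, with $\epsilon_3$ small.
5. A small $T$, and finally a large $L$.

Constants are independent of $T$ and $L$. **The exponents in $R^C$ and $r^C$ depend only on $n$.** A quantity is *negligible* if it is $O(R^CL^{-\epsilon})$.

We may change the coefficients for $|t|>T$. Extend $\omega$ constantly in $t$. Replace $f$ by $\theta_0(t)f+L^2\theta_1(t)$. Here $0\le\theta_0\le1$ equals $1$ on $[-T,T]$ and is supported in $(-2T,2T)$, while $\theta_1$ is nondecreasing, vanishes on $[-2T,2T]$, and equals $\pm1$ for $\pm t\ge3T$. Both are smooth. This preserves (2.1) and the bounds on the $X$-derivatives.

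### Wave packets

Let $\varphi_X$ be the normalized Gaussian coherent state at $X$. The map $Uw(X)=(2\pi)^{-n/2}\langle w,\varphi_X\rangle$ is an isometry into $L^2(\mathbb R^{2n})$. The Wick operator $\theta^W=U^*\theta U$ has Weyl symbol $\bar\theta=\theta*\pi^{-n}e^{-|X|^2}$.

Fix $\nu$ with $r^{\nu-2n}\ge L^{20}$, and set
$$[F]_\rho(X)=\int|F(Y)|\,\langle(X-Y)/\rho\rangle^{-\nu}dY.$$
Then $\|[F]_\rho\|\le C\rho^{2n}\|F\|$, and $[F]_\rho$ varies by a bounded factor on balls of radius $C\rho$.

Let $b$ be real with bounded derivatives of order $\ge2$, and let $\Phi_y$ be its Hamilton flow. The standard propagation estimate [T] is
$$|\langle e^{iyb^w}\varphi_Y,\varphi_X\rangle|\le C_k\langle Y-\Phi_yX\rangle^{-k},\qquad |y|\le1.$$
Let $\mathcal N=(|X-X_0|^2)^w$ be the harmonic oscillator centered at a point $X_0$, and let $0<\alpha\le1$. Expanding $\varphi_X$ in Hermite functions gives
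$$|Uw(X)|\le Ce^{C\alpha|X-X_0|^2}\|e^{-\alpha\mathcal N}w\|. \tag{3.1}$$
Suppose $|\partial^\beta c|\le C_\beta\langle X-X_0\rangle^3$ and $\rho\gtrsim\alpha^{-1/2}$. By Mehler's formula, the symbol of $e^{-\alpha\mathcal N}c^w$ and its derivatives are $O(\rho^3\langle(X-X_0)/\rho\rangle^{-k})$ for all $k$. Expanding $w$ in coherent states therefore gives
$$\|e^{-\alpha\mathcal N}c^we^{iyb^w}w\|\le C\rho^3[Uw]_\rho(\Phi_yX_0). \tag{3.2}$$

For bounded Lipschitz $\theta$, we also have
$$\|[b^w,\theta^W]w\|\le C\big\|(|\theta|+|H_b\theta|)[Uw]_1\big\|. \tag{3.3}$$
Indeed, $\theta^W$ is an integral of the projections onto the $\varphi_X$. The commutator of such a projection with the linear Taylor part of $b$ at $X$ is a constant multiple of its derivative along $H_b$. Integrate this term by parts. The quadratic remainder maps $\varphi_X$ to a uniformly Schwartz wave packet at $X$, which gives the other term. Estimating the two products separately also gives $\|[\omega^w,\theta^W]w\|\le C\log L\,\|\theta[Uw]_1\|$.

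### Two polynomial inequalities

**Lemma 4.** *If $I$ is an interval with $|I|\le1$, and $F=|f(\cdot,X)|$ or $F=|\nabla f(\cdot,X)|$, then $\sup_IF\le r|I|^{-1}\int_I(1+F)\,dt$.*

*Proof.* Take a subinterval of length $|I|r^{-1/2}$ containing a maximum point. On it, $f$ and $\nabla f$ differ by at most $1$ from Taylor polynomials in $t$ of degree independent of $L$. Use the equivalence of norms on such polynomials. ∎

Let $\mathbb D=\{y\in\mathbb C:|y|<4\}$, and let $\|\cdot\|_{\mathbb D}$ be the supremum norm on it.

**Lemma 5.** *Let $\mathcal V$ be a polynomial vector field and $q$ a polynomial, both of degree at most $d$. Let $\Gamma$ be a holomorphic integral curve of $\mathcal V$ on $\mathbb D$. Then*
$$\|q\circ\Gamma\|_{\mathbb D}\le A\int_{-1}^1|q\circ\Gamma|\,dy,$$
*where $A$ depends only on $d$, the dimension, and bounds for $\Gamma$ and for the coefficients of $\mathcal V$.*

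*Proof.* Regard $\mathcal V^kq$ as a polynomial in the point and in the coefficients of $\mathcal V$ and $q$. By Hilbert's basis theorem, $\mathcal V^jq=\sum_{k<j}c_k\mathcal V^kq$ for some $j$ and some polynomials $c_k$. Normalize the coefficients of $q$. Then $z=q\circ\Gamma$ solves a monic linear differential equation of order $j$ with bounded holomorphic coefficients. Hence $\|z\|_{\mathbb D}\le C\sum_{k<j}|z^{(k)}(0)|$.

If the lemma failed, Montel's theorem would give such functions with $\|z\|_{\mathbb D}=1$ tending locally uniformly to zero. This contradicts the last inequality. ∎

## 4. Geometry

As in [L3, §2.1], let $X_+(t)$ be the set of $X$ with $f(t',X)>0$ for some $t'\le t$. Let $X_-(t)$ be the set of $X$ with $f(t',X)<0$ for some $t'\ge t$. These open sets are disjoint. Let $\Sigma_t$ be the complement of their union, and put $\Sigma=\{(t,X):|t|\le T,\ X\in\Sigma_t\}$. At $(t_0,X)\in\Sigma$ we have $(t-t_0)f(t,X)\ge0$ for all $t$.

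Put $\delta=\pm\min(L,\operatorname{dist}(X,\Sigma_t))$ on $X_\pm(t)$, and $\delta=0$ on $\Sigma_t$. Then $\delta$ is $1$-Lipschitz in $X$ and nondecreasing in $t$. Moreover $\delta f\ge0$, and
$$|f|\le|\delta|\,(|\nabla f|+|\delta|)\qquad\text{if }|\delta|<L. \tag{4.1}$$

Let $f_i=f(t_i,\cdot)$, $i=1,2$, have nonzero gradients at $X$, with directions $\mathbf n_i$. Put $\theta=|\mathbf n_1-\mathbf n_2|/2$. Then, at $X$,
$$\theta^2\min_i|\nabla f_i|\le2\max_i\,|f_i|/|\nabla f_i|. \tag{4.2}$$
Otherwise, move a distance $\theta\min_i|\nabla f_i|$ in the directions $\pm(\mathbf n_1-\mathbf n_2)$. Since $|f_i''|\le1$, the pair $(f_1,f_2)$ has signs $(+,-)$ at one of these points and $(-,+)$ at the other. This contradicts (2.1).

Set $\mu=1+|\nabla f|$. A *tube* is a pair $(I,X_0)$, where $I\subset[-4T,4T]$ is a compact interval. Let $\Phi^I$ be the Hamilton flow of $b=b_I=\int_If\,dt$. The *curve*, *length* and *mass* of the tube are
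$$\gamma(y)=\Phi^I_yX_0\quad(|y|\le1),\qquad \ell=\frac12\int_I\mu(t,X_0)\,dt,\qquad N=\int_I\sup_{|y|\le1}|f(t,\gamma(y))|\,dt.$$
The curve stays within $3\ell$ of $X_0$, so
$$N\le\int_I|f(t,X_0)|\,dt+C\ell^2. \tag{4.3}$$
Put $\ell_{\min}=T^{1/4}\lambda^{1/2}$. The tube is *regular* if $N\le\lambda$ and $\ell_{\min}\le\ell\le L/R$.

**Lemma 6.** *For a regular tube, $|\nabla b|=2\ell(1+O(T^{1/4}))$ within $100\ell$ of $X_0$. If $\mathbf n(y)$ is the direction of $\nabla b(\gamma(y))$, then*
$$\int_I\sup_{\gamma}\big|\nabla f-|\nabla f|\mathbf n\big|\,dt\le C\sqrt{TN}. \tag{4.4}$$
*For the first assertion, the condition $N\le\lambda$ may be replaced by $\int_I|f(t,X_0)|\,dt\le\lambda$.*

*Proof.* Let $w(t)=\sup_\gamma|f(t,\cdot)|$ and $\mu(t)=\mu(t,X_0)$. Chebyshev's inequality for the measure $\mu\,dt$ gives $t_*\in I$ with $\mu(t_*)\ge\ell/(16T)$ and $w(t_*)\le N\mu(t_*)/\ell$. On $\gamma$ we have $|\nabla f(t_*)|\ge\mu(t_*)/2$. Let $\mathbf n_*$ be the direction of this gradient. By (4.2),
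$$\big|\nabla f-|\nabla f|\mathbf n_*\big|^2\le C\Big(w+N\frac{\mu+3\ell}{\ell}\Big)\Big(1+T\frac{\mu+3\ell}{\ell}\Big).$$
The Cauchy–Schwarz inequality gives (4.4) with $\mathbf n_*$ in place of $\mathbf n$.

Integrating in $t$ gives $\nabla b=\mathbf n_*\int_I|\nabla f|\,dt+O(\sqrt{TN})$ on $\gamma$. Since $\sqrt{TN}\le T^{1/4}\ell$ and $|b''|\le8T$, this proves the first assertion. It also gives $|\mathbf n-\mathbf n_*|\le C\sqrt{TN}/\ell$, and hence (4.4). For the last assertion, argue at the single point $X_0$. ∎

We shall use the following *shadowing property* of a regular tube. For an interval $I'\subset I$, (4.4) gives
$$H_{b_{I'}}(\gamma(y))=\beta(y)\gamma'(y)+O(\sqrt\lambda),\qquad \beta(y)=\frac{\int_{I'}|\nabla f(t,\gamma(y))|\,dt}{|\nabla b(\gamma(y))|}.$$
Let $y(s)$ solve $y'=\beta(y)$ with $y(0)=0$. If $\rho\ge\lambda$ and $|X-X_0|\le\rho$, Gronwall's inequality gives
$$|\Phi_s^{I'}X-\gamma(y(s))|\le2\rho \tag{4.5}$$
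for $|s|\le10$, as long as $|y(s)|\le1$.

For $p=(t_0,X_0)\in\Sigma$, define $I(p,\ell)=[t_-,t_+]$ by
$$\int_{t_-}^{t_0}\mu(t,X_0)\,dt=\int_{t_0}^{t_+}\mu(t,X_0)\,dt=\ell.$$
The mass of $(I(p,\ell),X_0)$ is continuous in $\ell$ and starts at $0$. It exceeds $\lambda$ before the interval leaves $[-4T,4T]$. Let **$\ell(p)$ be the first length at which the mass equals $\lambda$**.

**Lemma 7 (pinching).** *Let $p_1=(t_1,X_1)\in\Sigma$, $\ell<\ell(p_1)$, $\ell\le L/R$ and $\lambda\le\rho\le\ell^{1/4}$. Let $\gamma$ and $\mathbf n$ belong to the tube $(I(p_1,\ell),X_1)$, and put $J=I(p_1,\ell/2)$.*

*(a) There is an interval $[t_-^*,t_+^*]\supset J$ such that, for $t$ in it, $|y|\le1$ and $|Z|\le10\rho$,*
$$|\nabla f(t^*_\pm,\gamma(y)+Z)|\ge\ell,\qquad \delta(t,\gamma(y)+Z)=\mathbf n(y)\cdot Z+O(\rho^2/\ell).$$

*(b) Let $(I',X_0)$ be a tube of length $\ell'\le\ell/\rho^3$ whose curve passes within $\rho$ of $X_1$. Suppose that $t_1\in I'$, and that $X_0\in\Sigma_{t_0}$ for some $t_0\in I'$. Then $I'\subset J$, the curve stays within $2\rho$ of $\gamma$, and the mass is less than $\lambda$. If $\ell'\ge\ell_{\min}$, the mass is at most $C\rho^2\ell'/\ell$.*

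*Proof.* (a) Use the notation of the preceding proof. In the two components of $I(p_1,\ell)\setminus J$, choose $t^*_\pm$ with $\mu\ge\ell/(64T)$ and $w\le8\lambda\mu/\ell$. By (4.2), the directions of $\nabla f(t^*_\pm)$ on $\gamma$ are within $C\sqrt\lambda/\ell$ of $\mathbf n_*$, and hence of $\mathbf n$. Therefore
$$\frac{f(t^*_\pm,\gamma(y)+Z)}{|\nabla f(t^*_\pm,\gamma(y))|}=\mathbf n\cdot Z+O\Big(\frac{\lambda+|Z|^2}{\ell}\Big).$$
For $|Z|\le40\rho$, the two sides of the slab $|\mathbf n\cdot Z|\le C\rho^2/\ell$ thus lie in $X_+(t)$ and $X_-(t)$. This proves (a).

(b) We have $\int_{I'}\mu(t,X_1)\,dt\le3\ell'+\rho$, so $I'\subset J$. In (4.5) we have $\beta=O(T)$, which gives the assertion about the curve. Put $\eta=\rho^2/\ell$. By (a), $|\delta(t,X_0)|\le C\eta$ on $I'$. So $\int_{I'}|f(t,X_0)|\,dt\le C\eta\ell'$ by (4.1). If $\ell'\le\ell_{\min}$, (4.3) finishes the proof.

Otherwise, Lemma 6 gives $|\nabla b_{I'}|\ge\ell'$ near the curve. On the curve, $b_{I'}$ is constant and is $O(\eta\ell')$. Hence $b_{I'}$ takes both signs within $C\eta$ of each point of the curve. So does $\delta$, at suitable times in $I'$. By (a), $|\delta|\le C\eta$ on the curve for all $t\in I'$. Now (4.1) bounds the mass by $C\eta\ell'$. ∎

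## 5. A Cauchy–Riemann equation on a tube

Let $(I,X_0)$ be a regular tube. Let $0<\alpha\le1$ and $\max(r,\alpha^{-1/2})\le\rho\le R$. Put
$$\tilde w(y)=e^{-\alpha\mathcal N}e^{iy(b^w-b(X_0))}w,\qquad \lambda'=10\alpha^{-1}\log L.$$
Write $\mu=\mu(t,X_0)$, and let $e_*(t)$ be $L^{-5}$ plus the integrand in (4.4).

**Lemma 8.** *There are scalar functions $a,W$, real for real $y$, and a function $E$ with values in the bounded operators, with the following properties. They are continuous on $I\times\overline{\mathbb D}$ and holomorphic in $y$. For $y\in[-1,1]$,*
$$\big((f+\omega)^ww\big)^{\sim}=(aD_y+W+E)\tilde w+O\big(\rho^4L^{-1}[Uw]_\rho(\gamma(y))\big), \tag{5.1}$$
$$a\ge L^{-6},\qquad W=f(t,\gamma(y))+O(L^{-5}),\qquad \|E\|\le C\lambda'(e_*+r). \tag{5.2}$$
*With $A$ depending only on $n$ and $d$,*
$$\|a\|_{\mathbb D}\le C\Big(1+\frac\mu\ell\Big),\qquad \int_I\Big\|a-\frac\mu{2\ell}\Big\|_{\mathbb D}dt\le CT^{1/4},\qquad \|W\|_{\mathbb D}\le A\int_{-1}^1|W|\,dy, \tag{5.3}$$
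$$\int_I\|E\|_{\mathbb D}\,dt\le C\Big(\sqrt{TN\lambda'}+\lambda'\int_I|f''(t,X_0)|\,dt+\frac{\lambda'\ell}L+T\log L\Big). \tag{5.4}$$
*Finally, for real $\xi$, $y\in[-1,1]$ and $X_\xi=X_0+\xi\nabla b(X_0)/|\nabla b(X_0)|^2$,*
$$\int_I|f(t,\Phi^I_yX_\xi)-W-\xi a|\,dt\le C(T^{1/4}|\xi|+T\xi^2/\ell^2+L^{-5}). \tag{5.5}$$

*Proof.* Let $\hat f,\hat b,\hat\omega$ be the Taylor polynomials of degree $d$ at $X_0$, and let $\hat\Phi_y$ be the flow of $\hat b$. For $y\in\overline{\mathbb D}$, the point $\hat\Phi_yX_0$ stays within $10\ell$ of $X_0$. At $X_0$ we have $D\hat\Phi_y=\mathrm{Id}+O(T)$ and $D^2\hat\Phi_y=O(1/L)$. By the choice of $d$, the $2$-jets at $X_0$ of $\hat f\circ\hat\Phi_y$ and $f\circ\Phi^I_y$ differ by $O(L^{-5})$ for $y\in[-1,1]$.

With $Z=X-X_0$, write the first of these jets as
$$a\,(b-b(X_0))+W+q(Z),\qquad q(Z)=e\cdot Z+\tfrac12SZ\cdot Z,\qquad e\cdot\nabla b(X_0)=0.$$
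Since $b\circ\Phi^I_y=b$, for $y\in[-1,1]$ we have
$$e=O(e_*),\qquad a=\frac{|\nabla f|}{|\nabla b|}(\gamma(y))+O(e_*/\ell).$$
Apply Lemma 5 in the variables $Z/\ell$ to the flow and its linearization. This gives the bound for $W$ in (5.3), and $\|e\|_{\mathbb D}\le Ce_*$.

Now add $Ce_*(t)/\ell$ to $a$, and compensate in $e$ and $S$, so that $a\ge L^{-6}$ on $[-1,1]$. The bounds on $\hat\Phi_y$ give
$$\|a-a(t,0)\|_{\mathbb D}\le C(1+T\mu/\ell),\qquad \int_I\|S\|_{\mathbb D}\,dt\le C\int_I|f''(t,X_0)|\,dt+C\ell/L.$$
With Lemma 6, this proves (5.3). Taylor's formula gives (5.5). By Lemma 4, $|I|\,\|a\|_{\mathbb D}\le Cr$.

Define
$$E=e^{-\alpha\mathcal N}q^we^{\alpha\mathcal N}\mathbf 1_{\mathcal N\le\lambda'}+\hat\omega(t,\hat\Phi_yX_0).$$
The operator $q^w$ is quadratic in the creation and annihilation operators, and changes the eigenvalue of $\mathcal N$ by at most $4$. So $\|E\|\le C(|e|\sqrt{\lambda'}+|S|\lambda'+\log L)$. This gives (5.2) and (5.4).

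By Egorov's theorem, conjugating $(f+\omega)^w$ by $e^{iyb^w}$ gives the symbol $(f+\omega)\circ\Phi^I_y+O(L^{-1})$. The Taylor remainders that we omitted, and their derivatives, are $O(rL^{-1}\langle Z\rangle^3)$. Also,
$$\|e^{-\alpha\mathcal N}q^w\mathbf 1_{\mathcal N>\lambda'}e^{\alpha\mathcal N/2}\|\le C\lambda'L^{-4}.$$
Since $((b^w-b(X_0))w)^\sim=D_y\tilde w$, (5.1) follows from (3.2). ∎

### The Cauchy formula

Let $I=[t_-,t_+]\ni t_0$ and $\mathcal L=\partial_t-aD_y=\partial_t+ia\partial_y$. Here $a$ is continuous on $I\times\overline{\mathbb D}$, holomorphic in $y$, and positive on $I\times[-1,1]$. Put $s(t)=\int_{t_0}^ta(t',0)\,dt'$. Assume, for a small $\eta$, that
$$|s(t_\pm)\mp\tfrac12|\le\eta,\qquad \int_I\|a-a(t,0)\|_{\mathbb D}\,dt\le\eta. \tag{5.6}$$
Integrating along the complex characteristics $\dot y=ia$, we solve, for $|y|\le2$,
$$\mathcal Lz=0,\quad z(t_0,y)=y;\qquad \mathcal L\Gamma=-\Gamma E,\quad \Gamma(t_0,y)=\mathrm{Id}.$$
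Then $z_y=1+O(\eta)$ and $\|\Gamma\|\le\exp\int_I\|E\|_{\mathbb D}\,dt$. Since $z_t=-iaz_y$, for $y,y_0\in[-1,1]$ we have
$$|z(t,y)-y_0|\ge\frac12\Big|y-y_0-i\int_{t_0}^ta(t',y_0)\,dt'\Big|.$$

Let $\zeta$ be a cutoff in the rectangle $I\times[-1,1]$, equal to $1$ near $(t_0,y_0)$. Stokes' formula for $\zeta F\,dz/(z-y_0)$ gives
$$F(t_0,y_0)=\frac i{2\pi}\iint\mathcal L(\zeta F)\frac{z_y}{z-y_0}\,dt\,dy. \tag{5.7}$$
If $a\ge L^{-6}$, the $L^2_t$ norm of the kernel is at most $Ck(y-y_0)$, where
$$k(y)=\min(|y|^{-1},L^3|y|^{-1/2}),\qquad \int_{-5}^5k\,dy\le C\log L.$$

The next lemma turns (Ψ) into decay.

**Lemma 9.** *For every $A\ge1$ there are $\eta,c_1,C_1>0$ with the following property. Let $a$ satisfy (5.6). Let $w$ be continuous on $I\times\overline{\mathbb D}$, holomorphic in $y$, and real for real $y$, with $\int_I\|w\|_{\mathbb D}\,dt\le A$. Put $S_{y,\xi}(t)=\int_{t_0}^t(w+\xi a)(t',y)\,dt'$, and assume:*

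*(i) $S_{y,\xi}(t_2)\le\max(S_{y,\xi}(t_1),S_{y,\xi}(t_3))+\eta$ whenever $t_1\le t_2\le t_3$, $y\in[-1,1]$ and $\xi\in[-1/\eta,1/\eta]$;*

*(ii) for some $y\in[-1,1]$, we have $\sup_I|S_{y,\xi}|\ge1/A$ for all real $\xi$.*

*Then there is $\varphi\in C^1(I\times[-1,1])$ with*
$$\mathcal L\varphi=w,\qquad \varphi(t_0,0)=0,\qquad |\varphi|+|\varphi_y|\le C_1,$$
*and $\operatorname{Re}\varphi\ge c_1$ on the boundary of the rectangle.*

*Proof.* Otherwise, take counterexamples $(a_j,w_j)$ with $\eta=c_1=1/j$ and $C_1=j$. Reparametrize time so that $I=[-1,1]$, $t_0=0$, and $\|a_j\|_{\mathbb D}+\|w_j\|_{\mathbb D}$ is constant on each half. The coefficients are then uniformly bounded. Along a subsequence, $s_j\to s$ and $\int_0^tw_j\,dt'\to F(t,y)$, locally uniformly on $I\times\mathbb D$. The function $s$ is nondecreasing, and $s(\pm1)=\pm1/2$.

Fix $y\in[-1,1]$. In the limit, (i) holds for $F+\xi s$ with $\eta=0$ and all real $\xi$. If $s(t_1)<s(t_3)$, choose $\xi$ to make the values at $t_1$ and $t_3$ equal. This shows that the curve $t\mapsto(s(t),F(t,y))$ lies below its chords. Consequently
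$$F(t,y)=F_0(s(t),y)+D(t,y),$$
where $F_0$ is continuous, convex in $s$, and holomorphic in $y$. The function $D$ vanishes when $|s(t)|<1/2$. When $s(t)=\pm1/2$, it satisfies $0\le D(t,y)\le D(\pm1,y)$.

Solve $\mathcal L_j\phi_j=w_j$, $\phi_j(0,y)=0$, along the characteristics. Then $z_j\to y-is(t)$. An integration by parts shows that $\phi_j\to\phi_0(s(t),y)+D(t,y)$ uniformly, where
$$\phi_0(s,y)=F_0(s,y)-i\int_0^s\partial_yF_0\big(s',y-i(s-s')\big)\,ds'.$$
We have $(\partial_s+i\partial_y)\phi_0=\partial_sF_0$. Thus $\Delta\operatorname{Re}\phi_0=\partial_s^2F_0\ge0$ in the sense of distributions.

Let $\mathsf h$ be the harmonic function on $[-\frac12,\frac12]\times[-1,1]$ with boundary values $\operatorname{Re}\phi_0$ on $y=\pm1$, and $\operatorname{Re}\phi_0+(1-y^2)D(\pm1,y)$ on $s=\pm1/2$. Then $\mathsf h(0,0)\ge0$. If equality held, the strong maximum principle would give $D=0$ and $\partial_s^2F_0=0$. Then $F(t,y)=v(y)s(t)$ for some $v$, contrary to (ii). So $\mathsf h(0,0)=4c>0$.

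By dilation and Runge's theorem, there is a polynomial $H$ with $|\operatorname{Re}H(y-is)-\mathsf h|\le c$ on the rectangle. Put $\varphi_j=\phi_j-H(z_j)+H(0)$. These functions and their $y$-derivatives are uniformly bounded, and $\operatorname{Re}\varphi_j\ge2c-o(1)$ on the boundary. This is a contradiction. ∎

## 6. Concentration on the pinched set

Put $\ell_*=LR^{-2}$ and $\Omega=\{p\in\Sigma:\ell(p)>\ell_*\}$, with sections $\Omega_t$. Let $\rho_0=C_*\sqrt{\log L}$, where $C_*$ is a large constant depending only on $n$.

**Proposition 10.** *The $L^2$ norm of $Uu$ on $\{\operatorname{dist}(X,\Omega_t)>\rho_0\}$ is negligible.*

*Proof.* Put $G=[Ug]_r+L^{-1}[Uu]_r$ and $\mathcal G(X)=\|G(\cdot,X)\|_{L^2_t}$. Then $\|\mathcal G\|$ is negligible.

At any center $X_0$, the Taylor expansion and truncation in Lemma 8, with $y=0$ and $a=0$, give the following equation for $\tilde u=e^{-\alpha\mathcal N}u$ and fixed $\alpha$:
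$$\partial_t\tilde u=(f(t,X_0)+E)\tilde u+O(r^4G(t,X_0)),\qquad \|E\|\le C_n\sqrt{\lambda'}\,|\nabla f|+C\lambda'. \tag{6.1}$$

**Step 1: points far from $\Sigma$.** Suppose $\delta(t_0,X_0)\ge\rho_0$. For $t\ge t_0$, $f$ is nonnegative within $\rho_0$ of $X_0$. So $|\nabla f|\le f/\rho_0+\rho_0/2$ at $X_0$. Take $\alpha=1$. For large $C_*$ we get $\|E\|\le f+C\log L$. Integrating (6.1) backward from $T$ gives
$$|Uu(t_0,X_0)|\le Cr^4L^{CT}\mathcal G(X_0).$$
The case $\delta\le-\rho_0$ is symmetric. Thus $Uu$ is negligible on $\{|\delta|\ge\rho_0\}$.

**Step 2: the sets for the iteration.** Let $\ell_j=LR^{-1}r^{-6j}$, for the $j\ge0$ with $\ell_j\ge\ell_*$. Let $\mathcal Z_j$ consist of the $(t,X)$ for which no $(t,Y)\in\Sigma$ has both $|X-Y|\le\rho_0$ and $\ell(t,Y)>\ell_j$.

Take $(t_0,X)\in\mathcal Z_{j+1}$ with $|t_0|\le T$ and $|\delta|<\rho_0$. Choose $p=(t_0,X_0)\in\Sigma$ with $|X-X_0|\le\rho_0$. Then $\ell=\ell(p)\le\ell_{j+1}$. The tube $(I,X_0)$ with $I=I(p,\ell)$ has mass exactly $\lambda$.

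By Lemma 7(b) with $\rho=r^2$, every $(t,Y)$ with $t\in I$ and $\operatorname{dist}(Y,\gamma)\le r^2/2$ belongs to $\mathcal Z_j$. Let $\mathcal U$ be the Hardy–Littlewood maximal function, in $t$, of $[(\mathbf 1_{\mathcal Z_j}+L^{-1})Uu]_{r^2}$. By the choice of $\nu$,
$$|I|^{-1}\int_I[Uu]_r(t,\gamma(y))\,dt\le C\,\mathcal U(t_0,\gamma(y)). \tag{6.2}$$

Take $\alpha=\alpha_0$. We claim that
$$\|e^{-\alpha\mathcal N}u(t_0)\|\le\int_{-1}^1k(y)\big(R\,\mathcal G+e^{-c_1\lambda/4}\,\mathcal U(t_0,\cdot)\big)(\gamma(y))\,dy, \tag{6.3}$$
where $c_1\in(0,1/5]$ depends only on $n$ and $d$.

**Step 3: proof of (6.3) if $\ell\le\ell_{\min}$.** By (4.3), $\int_I|f(t,X_0)|\,dt\ge\lambda/2$. By symmetry, we may assume $\int_{t_0}^{t_+}f(t,X_0)\,dt\ge\lambda/4$. By Lemma 4, $\int_{t_0}^tf\,dt'\ge\lambda/5$ for $t\in[t_+-|I|/r^2,t_+]$. In (6.1) we have $\int_I\|E\|\,dt\le\lambda/100$ for small $T$. Integrate (6.1) from $t_0$ to such a time $t$, and average over $t$. Since $\gamma$ is within $r$ of $X_0$, (3.2) and (6.2) give (6.3).

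**Step 4: proof of (6.3) if $\ell\ge\ell_{\min}$.** The tube is regular. Use Lemma 8 with $\rho=r$. We check the hypotheses of Lemma 9 for $w=W/\lambda$, with $A$ depending only on $n$ and $d$.

The bound on $w$ and, for small $T$, condition (5.6) follow from (5.3). By (2.1), every time primitive of $f(\cdot,Y)$ satisfies the inequality in (i) with $\eta=0$. So (5.5) gives (i) for small $T$.

For (ii), suppose that for each $y$ some $\xi(y)$ satisfies $\sup_I|S_{y,\xi(y)}|\le\theta$. Errors $O(L^{-4})$ are harmless in what follows. Since $p\in\Sigma$, both $\int_{t_0}^{t_\pm}f(t,X_0)\,dt$ are nonnegative. This forces $|\xi(0)|\le C\theta$. Next, $\int_If(t,\gamma(y))\,dt=b(X_0)$ is independent of $y$, so $|\xi(y)|\le C\theta$ for all $y$. Thus $|\int_{t_0}^tw\,dt'|\le C\theta$. Since $f(\cdot,\gamma(y))$ changes sign at most once, $\int_I|w(t,y)|\,dt\le C\theta$ for each $y$. By (5.3) and $N=\lambda$, $\theta$ is bounded below in terms of $n$ and $d$. This proves (ii).

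Let $\varphi$ be given by Lemma 9. By Lemma 4, $|\varphi_t|\le|w|+C_1a\le Cr/|I|$. So $\operatorname{Re}\varphi\ge c_1/2$ and $|z|\ge1/8$ in a boundary layer of relative thickness $r^{-2}$. Choose $\zeta=1$ outside this layer, with $|\mathcal L\zeta|\le Cr^3/|I|$.

By (5.4), $\int_I\|E\|_{\mathbb D}\,dt\le c_1\lambda/10$ for small $T$. Apply (5.7) to $F=e^{-\lambda\varphi}\Gamma\tilde u$, with $y_0=0$. By (5.1),
$$\|\mathcal LF\|\le Ce^{(C_1+1)\lambda}r^4G(t,\gamma(y)).$$
On $\operatorname{supp}\mathcal L\zeta$, we have $\|F\|\le Cr^3e^{-2c_1\lambda/5}[Uu]_r(t,\gamma(y))$. Choose $\epsilon_2$ so that $e^{(C_1+1)\lambda}\le R^{1/2}$. For small $\epsilon_3$, (6.2) now gives (6.3).

**Step 5: summation.** Fix $t_0$. If $\ell(p)\le r$, we may replace $\gamma(y)$ by $X$ in (6.3), at the cost of a constant. Sort the other points $X$ by the dyadic $\ell'$ with $\ell'\le\ell(p)<2\ell'$, and by the cube of diameter $\ell'$ in a fixed grid that contains $X$.

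For such a cube, with center $X_c$, let $I'\ni t_0$ be the interval with $\int\mu(t,X_c)\,dt=\ell'/2$ on each side of $t_0$. Then $I'\subset I$ for every point assigned to this cube. In (4.5) we have $1/5\le\beta\le1$, so
$$\int_{-1}^1k(y)\mathcal G(\gamma(y))\,dy\le C\int_{-5}^5k(s)\mathcal G(\Phi_s^{I'}X)\,ds.$$
The same holds for $\mathcal U$. The flow $\Phi^{I'}$ depends only on the cube and $t_0$. It preserves measure and keeps the cube in a fixed dilate of itself. There are $O(\log L)$ values of $\ell'$.

Choose $\alpha_0$ so that the factor in (3.1), for $|X-X_0|\le\rho_0$, is at most $e^{c_1\lambda/16}$. Minkowski's inequality and the maximal theorem then give, for small $\epsilon_3$,
$$\|Uu\|_{L^2(\mathcal Z_{j+1})}\le R^CL^{-\epsilon}+e^{-c_1\lambda/8}\|Uu\|_{L^2(\mathcal Z_j)}.$$
Iterate $j_*=\lceil8/(c_1\epsilon_2)\rceil$ times, having chosen $\epsilon_3$ so small that $r^{6j_*}\le R$. Then $Uu$ is negligible on $\mathcal Z_{j_*}$, which contains the set in the proposition. ∎

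## 7. Smoothing on the pinched set

### A weight

Let $\mu^\sharp=\mu$ where $|\delta|<R^2$, and $\mu^\sharp=1$ elsewhere. Define
$$\mathfrak m_\pm(t,X)=\Big(\sup_{\pm(t'-t)\ge0}\mu^\sharp(t',X)\Big)^{-1},\qquad \mathfrak m=\mathfrak m_++\mathfrak m_-.$$
Then $c/L\le\mathfrak m\le2$. In $t$, the function $\mathfrak m_+$ is nondecreasing and $\mathfrak m_-$ is nonincreasing.

**Lemma 11.** *If $\mathfrak m(t,X)\le2/\ell_*$, then $\mathfrak m\mu\le2$ and $|f''|^2\le C\mathfrak m\mu$ at $(t,X)$.*

*Proof.* There are times $t'\le t\le t''$ at which $\mu\ge1/(2\mathfrak m)$ and $|\delta|<R^2$. By monotonicity, $|\delta(t,X)|<R^2$. Hence $\mathfrak m\mu\le2$.

By (4.1) and (4.2), the gradient directions at $t'$ and $t''$ differ by $o(1)$. Let $\mathbf n'$ be the first one. Take a unit vector $e$ with $e\cdot\mathbf n'\ge1/2$, and let $s=c\sqrt{\mu/\mathfrak m}$ with $c$ small. Then $2R^4\le s\le2c/\mathfrak m$. Therefore $f(t',X+se)>0>f(t'',X-se)$, and so $f(t,X+se)\ge0\ge f(t,X-se)$.

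Since $|f(t,X)|\le s\mu$, Taylor's formula gives
$$|f''(e,e)|\le C(\mu/s+s/L)\le C\sqrt{\mathfrak m\mu}.$$
The vectors $e$ fill a spherical cap of fixed size, so this bounds $f''$. ∎

### Local reference functions

The set $\Omega$ lies in $|X|\le CL$. Put $\ell_\circ=LR^{-8}$. Partition $\Omega$ into at most $R^C$ nonempty sets $\Omega_j$, of diameter at most $R^{-9}$ in $t$ and at most $\ell_\circ$ in $X$. Choose $p_j=(t_j,X_j)\in\Omega_j$, and put
$$I_j=I(p_j,\ell_\circ),\qquad b_j=b_{I_j},\qquad \Phi^j=\Phi^{I_j},\qquad \mathbf n_j=\nabla b_j/|\nabla b_j|.$$
Let $\Pi_j$ be the projection of $\Omega_j$ to $\mathbb R^{2n}$. Let $\mathcal W_j$ consist of the $(t,X)$ with $|t|\le T$, $|t-t_j|\le2R^{-9}$, and $\operatorname{dist}(\Phi^j_sX,\Pi_j)<10R$ for some $|s|\le1/2$.

Take $(t_0,X)\in\mathcal W_j$, and a corresponding $p'=(t',X')\in\Omega_j$ with $|\Phi^j_sX-X'|<10R$. Apply Lemma 7 at $p'$, with $\ell=\ell_*$ and $\rho=40R$. Denote its curve by $\gamma_*$. Its interval $J$ contains $I_j$, and also every $I_i$ with $(t_0,X)\in\mathcal W_i$. Indeed, $I_i\cup I_j$ is an interval containing $t'$, on which $\int\mu(t,X')\,dt\le C\ell_\circ$.

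By (4.5), $X$ is within $20R$ of $\gamma_*$. Lemma 7 now has three consequences.

1. There is $X_0\in\Sigma_{t_0}$ within $21R$ of $X$. The tube $(I_j,X_0)$ is regular, has mass $O(R^{-4})$, and its curve stays within $80R$ of $\gamma_*$.
2. For $t\in J$, we have $\mathfrak m\le2/\ell_*$ within $200R$ of $\gamma_*$.
3. Let $c=f(t,\cdot)$ with $t\in J$, or $c=b_i$ with $I_i\subset J$. Within $100R$ of the curve of $(I_j,X_0)$, and for $t\in J$,
$$\nabla c=|\nabla c|\,\mathbf n_j+O(R^C),\qquad \delta=b_j/|\nabla b_j|+O(R^C/L). \tag{7.1}$$

To see (7.1), note that $c$ has the sign of $\mathbf n\cdot Z$, or vanishes, outside the slab in Lemma 7(a). This slab has thickness $O(R^4/L)$. Since $|c''|\le1$ and $|\nabla c|\le CL$, we get $c=|\nabla c|\,\mathbf n\cdot Z+O(R^C)$ and $\nabla c=|\nabla c|\mathbf n+O(R^C)$ for $|Z|\le200R$. Apply this also to $b_j$, whose gradient has size comparable to $\ell_\circ$.

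### Smoothing along the flow

Choose $\varrho_0\in C_c^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\dots,d$. Put $\varrho(y)=R\varrho_0(Ry)$, and
$$S_j=\int\varrho(y)e^{iyb_j^w}dy,\qquad u_j=S_ju.$$
Then $\|S_j\|\le C$ and $\|b_j^wS_j\|\le CR$.

**Lemma 12.** *The functions $U(u_j-u)$ and $U\mathcal Pu_j$ are negligible in $L^2(\mathcal W_j)$.*

*Proof.* Let $(t_0,X)$ and $X_0$ be as above. Use Lemma 8 on $(I_j,X_0)$, with $\alpha=R^{-2}$ and $\rho=R$. The factor in (3.1) is then bounded. Condition (5.6) holds because $|t_0-t_j|\sup\mu\le C\ell_\circ/R$.

By Lemma 11, $\int_{I_j}|f''(t,X_0)|\,dt\le C\sqrt{\ell_\circ/\ell_*}=CR^{-3}$. Hence (5.3) and (5.4) give $\int_{I_j}\|W+E\|_{\mathbb D}\,dt\le\log R$ for small $T$. By (4.1), (5.2), (5.3) and (7.1), the quantities $a$, $a_y$, $W$ and $E$ are $O(R^C)$ for $y\in[-1,1]$.

Define $\Gamma$ using $W+E$ in place of $E$. Apply (5.7) to $\Gamma\tilde u$, with $\zeta$ a fixed function of $(s(t),y)$ equal to $1$ for $|s|\le1/3$, $|y|\le1/2$. For real $|y|\le1/8$, this gives $\tilde u(t_0,y)=F_1(y)+F_2(y)$. The term $F_1$ comes from $\mathcal L\zeta$, and is holomorphic for $|y|\le1/8$. We have
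$$\sup_{|y|\le1/8}\|F_1\|\le R^C\int_{-1}^1\big\|[Uu]_R(\cdot,\Phi^j_{y'}X)\big\|_{L^2_t}\,dy',$$
$$\|F_2(y)\|\le R^C\int_{-1}^1k(y-y')\big\|([Ug]_R+L^{-1}[Uu]_R)(\cdot,\Phi^j_{y'}X)\big\|_{L^2_t}\,dy'.$$
In $L^2_X$, the first majorant is $O(R^C)$ and the second is negligible, uniformly in $y$.

Let $b_0=b_j(X_0)$, so that $|b_0|\le1$. Put $\mathcal A(y)=aD_y+W+E$, with coefficients evaluated at $(t_0,y)$. Then
$$e^{-\alpha\mathcal N}(u_j-u)=\int\varrho(y)e^{iyb_0}\tilde u(y)\,dy-\tilde u(0).$$
Up to the negligible errors from (5.1),
$$e^{-\alpha\mathcal N}[S_j,(f+\omega)^w]u=\int\varrho(y)e^{iyb_0}\big(\mathcal A(y)-\mathcal A(0)\big)\tilde u(y)\,dy.$$
By the vanishing moments and Cauchy's estimates, $F_1$ contributes at most $CL^2R^{-d}\sup\|F_1\|$ to each expression. The contribution of $F_2$ is negligible, after an integration by parts in the term with $D_y$. Since $\mathcal Pu_j=S_jg+[S_j,(f+\omega)^w]u$, (3.1) finishes the proof. ∎

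### Gluing

Let
$$d_j(X)=\inf_{|s|\le1}\big(10|s|+R^{-1}\operatorname{dist}(\Phi^j_sX,\Pi_j)\big).$$
Choose a smooth even $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
$$\chi_j=\chi(R^9(t-t_j))\,\chi(d_j(X)),\qquad \theta_j=\chi_j\prod_{i<j}(1-\chi_i),\qquad \theta=\sum_j\theta_j.$$
Then $\theta=1$ within $R$ of $\Omega_t$. For $|t|\le T$, the set $\mathcal W_j$ contains the $3R$-neighborhood, in $X$, of $\operatorname{supp}\chi_j$. By construction, $|\nabla\chi_j|+|H_{b_j}\chi_j|\le C$. So (7.1) gives
$$|\partial_t\theta_j|+|H_f\theta_j|+|H_{b_j}\theta_j|\le R^C.$$

Define $v_j=\theta_j^Wu_j$ and $v=\sum_jv_j$. Then
$$u-v=(1-\theta)^Wu+\sum_j\theta_j^W(u-u_j),$$
$$\mathcal Pv=\sum_j\theta_j^W\mathcal Pu_j+\sum_j[\mathcal P,\theta_j^W](u_j-u)-[\mathcal P,(1-\theta)^W]u.$$
Proposition 10, Lemma 12 and (3.3) therefore give
$$\|u-v\|\text{ and }\|\mathcal Pv\|\text{ are negligible},\qquad \|v_j(t)\|+\|b_j^wv_j(t)\|\le R^C\|u(t)\|. \tag{7.2}$$

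## 8. The multiplier

For $|t|\le T$, set
$$M=\delta+\Theta+\kappa,\qquad \Theta=K\big((t+T)\mathfrak m_+-(T-t)\mathfrak m_-\big),\qquad \tilde{\mathfrak m}=\mathfrak m+\frac{\log L}L.$$
Then $|\Theta|\le2\mathfrak m$, and $\partial_tM\ge K\tilde{\mathfrak m}$ in the sense of distributions. Integration by parts gives
$$K\iint\tilde{\mathfrak m}|Uv|^2\le-2\operatorname{Re}\int\big\langle\mathcal Pv+(f+\omega)^wv,\,M^Wv\big\rangle\,dt. \tag{8.1}$$

We estimate the right side at fixed $t$. For vectors, $O(B)$ now means a norm at most $CB\|u(t)\|$. All symbols below, and their derivatives, are bounded by a fixed power of $L$. By pseudolocality, their action on $v_j$, also in compositions, is determined up to $O(L^{-10})$ by their values within $R$ of $\operatorname{supp}\theta_j$. **All symbol estimates below refer to these neighborhoods.** There $|\delta|\le CR$, and Lemma 11 and (7.1) apply. Since $|f'''|\le C/L$, the bound $|f''|\le C\sqrt{\mathfrak m\mu}$ extends to balls of radius $CR$.

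**Step 1: the multiplier is small on $v$.** By (7.1), $\bar M-b_j/|\nabla b_j|$ and all its derivatives are $O(R^C/L)$. So (7.2) gives
$$M^Wv=O(R^{C_0}/L), \tag{8.2}$$
with $C_0$ depending only on $n$.

**Step 2: the region where $\nabla f$ is small.** Put $a_j=\nabla f\cdot\nabla b_j/|\nabla b_j|^2$. On the line $X+\mathbb R\mathbf n_j$, there is a point of $\Sigma_t$ within $CR$ of $X$. At that point $f=0$ and $b_j=O(R^C)$. Taylor's formula and Lemma 11 give
$$f-a_jb_j=O(R^C\sqrt{\mu/L}).$$
The derivatives of order $\ge3$ of this function are $O(R^C/L)$. By interpolation on unit balls, all its derivatives satisfy the displayed bound. So do $a_j$, $\{a_j,b_j\}$ and their derivatives. Hence
$$f^wv_j=a_j^wb_j^wv_j+c_j^wv_j,$$
where $a_j$, $c_j$ and their derivatives are $O(R^C\sqrt{\mu/L})$.

Put $F=(f+\psi_t+\omega_1)^w$. For $\sqrt L\le\mu_0\le L$, let
$$\phi=\big(1-\chi(|\nabla f|/\mu_0)\big)\,\chi(20\delta/\mu_0).$$
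In our neighborhoods, $1-\phi^2$ is supported where $\mu\le3\mu_0$. By (2.4) and (7.2), after increasing $C_0$ independently of $\mu_0$,
$$Fv=O(R^{C_0}),\qquad (1-\phi^2)^wFv=O(R^{C_0}\sqrt{\mu_0/L}). \tag{8.3}$$
Fix $\mu_0=LR^{-4C_0-2}$.

**Step 3: the region where $\nabla f$ is large.** Near $\operatorname{supp}\phi$, the set $\Sigma_t$ is the smooth hypersurface $f=0$, and $\delta$ is its signed distance. Thus $f=a\delta$ with $a$ comparable to $|\nabla f|$, and
$$|\partial^\beta\delta|\le C_\beta\mu_0^{1-|\beta|},\qquad |\partial^\beta a|\le C_\beta a\mu_0^{-|\beta|}.$$
Explicitly, $a=\int_0^1\nabla f(X-s\delta\nabla\delta)\cdot\nabla\delta\,ds$. By Lemma 11,
$$a=|\nabla f|+O(R),\qquad |\delta''|\le C\sqrt{\mathfrak m/\mu},\qquad |\nabla a|+\mu|\nabla\phi|\le C\sqrt{\mathfrak m\mu}.$$

Let $\sigma=\phi a^{1/2}$ and $\sigma_1=\phi a^{-1/2}$. Then $\sigma\delta=\sigma_1f$, and $\sigma^w\sigma_1^w-(\phi^2)^w$ has norm at most $R^CL^{-2}$. By (8.2) and (8.3),
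$$\big|\langle Fv,M^Wv\rangle-\langle\sigma_1^wFv,\sigma^wM^Wv\rangle\big|\le\frac{C}{RL}\|u(t)\|^2. \tag{8.4}$$

We compare both vectors in the second inner product with $w=\sigma_1^wf^wv+\kappa\sigma^wv$. On $\operatorname{supp}\phi$ we have $\bar\delta=\delta+\frac14\Delta\delta+O(\mu_0^{-3})$. The calculus gives, modulo $O(R^CL^{-3/2})$,
$$\sigma^wM^Wv-w=\Big(\sigma\Theta+\tfrac14\sigma\Delta\delta+\tfrac1{2i}\{\sigma,\delta\}-\tfrac1{2i}\{\sigma_1,f\}\Big)^Wv,$$
$$\sigma_1^wFv-w=\big(\sigma_1(\psi_t+\omega_1-\kappa a)\big)^Wv.$$
For the smooth symbols here, Weyl and Wick quantization agree to the stated order, because their derivatives are $O(R^CL^{-3/2})$. For the term $\sigma\Theta$, use $|\nabla\sigma|\le R^CL^{-1/2}$ and $|\Theta|\le R^C/L$.

Each symbol on the right is bounded by $C\tilde{\mathfrak m}^{1/2}$. This follows from the estimates above, from $\mathfrak m\mu\le2$, and from (2.4). For any vectors, $\operatorname{Re}\langle w+e_1,w+e_2\rangle\ge-\frac14\|e_1-e_2\|^2$. So (8.4) gives
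$$\operatorname{Re}\langle Fv,M^Wv\rangle\ge-C\int\tilde{\mathfrak m}|Uv|^2dX-\frac C{RL}\|u(t)\|^2. \tag{8.5}$$

**Step 4: the term $iH_f\psi$.** We have
$$2\operatorname{Re}\langle i(H_f\psi)^wv,M^Wv\rangle=\langle i[M^W,(H_f\psi)^w]v,v\rangle.$$
The symbol of this commutator is $\{\bar M,H_f\psi\}+O(R^CL^{-2})$, and its derivatives are $O(R^CL^{-2})$. Let $\mathbf t=H_{b_j}/|\nabla b_j|$. By Step 1 and (7.1), $H_{\bar M}=\mathbf t+O(R^C/L)$ and $H_f=|\nabla f|\mathbf t+O(R^C)$. Thus (2.3) gives
$$\{\bar M,H_f\psi\}=|\nabla f|\,\psi''(\mathbf t,\mathbf t)+O\Big(\frac{\log L}L\Big)\ge-C\frac{\log L}{L}.$$
Passing to Wick quantization, we see that (8.5) also holds with $i(H_f\psi)^w$ in place of $F$.

**Conclusion.** The constant multiplying $\int\tilde{\mathfrak m}|Uv|^2$ in these estimates is independent of $K$, as long as $KT\le1$. Choose $K$ large enough to absorb these terms in (8.1). By (8.2),
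$$\frac{\log L}{L}\|v\|^2\le\frac{CR^{C_0}}{L}\|\mathcal Pv\|+\frac C{RL}.$$
By (7.2), $\|\mathcal Pv\|\le CR^CL^{-\epsilon}$ and $\|v\|\ge1-CR^CL^{-\epsilon}$. The exponents of $R$ depend only on $n$. So, for small $\epsilon_1/\epsilon$, the right side is $o(1/L)$ while $\|v\|\to1$. This contradiction proves Proposition 3, and with it Theorems 2 and 1. ∎

## References

[BF] R. Beals and C. Fefferman, *On local solvability of linear partial differential equations*, Ann. of Math. 97 (1973), 482–498.

[D1] N. Dencker, *The resolution of the Nirenberg–Treves conjecture*, Ann. of Math. 163 (2006), 405–444.

[D2] N. Dencker, *The solvability of pseudo-differential operators*, in Phase Space Analysis of Partial Differential Equations, Vol. I, Scuola Normale Superiore, Pisa, 2004.

[D3] N. Dencker, *On the solvability of systems of pseudodifferential operators*, arXiv:0801.4043.

[DW] N. Dencker and J. Wittsten, *On the microlocal properties of the range of systems of principal type*, arXiv:1108.2124.

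[H1] L. Hörmander, *Propagation of singularities and semiglobal existence theorems for (pseudo-)differential operators of principal type*, Ann. of Math. 108 (1978), 569–609.

[H2] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, 1985.

[L1] N. Lerner, *Sufficiency of condition (ψ) for local solvability in two dimensions*, Ann. of Math. 128 (1988), 243–258.

[L2] N. Lerner, *Nonsolvability in $L^2$ for a first order operator satisfying condition (ψ)*, Ann. of Math. 139 (1994), 363–393.

[L3] N. Lerner, *Cutting the loss of derivatives for solvability under condition (Ψ)*, Bull. Soc. Math. France 134 (2006), 559–631; arXiv:math/0512455.

[NT] L. Nirenberg and F. Treves, *On local solvability of linear partial differential equations I, II*, Comm. Pure Appl. Math. 23 (1970), 1–38 and 459–509.

[T] D. Tataru, *Phase space transforms and microlocal analysis*, in Phase Space Analysis of Partial Differential Equations, Vol. II, Scuola Normale Superiore, Pisa, 2004.

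[Z] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
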